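\documentclass[aps,prl,twocolumn,groupedaddress]{revtex4}

\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\KL}{\mathcal{D}}
\newcommand{\Ent}{\mathrm{Ent}}

\begin{document}

\title{Absolutely Continuous Structure Factor and Loss of Cold-Start Order\\
in the $3D$ Random Field $XY$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove three results for the 3D random field $XY$ model at every positive
temperature.  They hold for Gaussian fields, and for any bounded isotropic
field distribution after an arbitrarily slight Gaussian broadening.  The
structure factor of a sample is bounded in $L^q$ for $q<7/5$, uniformly in
the size $L$, so it has neither $\delta$-function peaks nor a singular
continuous part.  The sample-averaged spin correlation decays pointwise, at
least as fast as $r^{-1/7}$.  After a time $t$ of heat-bath dynamics from any
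initial state, the mean squared magnetization is at most of order
$(\ln t)^{-1/4}+L^{-1/2}$.  For unbroadened fields of fixed length we obtain
only an explicit upper bound on the magnetization.
\end{abstract}

\pacs{75.10.Nr, 74.25.Uv, 64.60.De, 05.50.+q}

\maketitle

The effect of weak pinning on a vortex lattice was first analyzed by
Larkin,\cite{Lar70} and the random-field $XY$ model (RFXYM) is the simplest
spin model of that problem.  We write a spin as a unit complex number
$s_x=e^{i\phi_x}$, and identify $\mathbb{C}$ with the plane.  The Hamiltonian
is
\begin{equation}
  H ~=~ -J\sum_{\langle xy\rangle} s_x\cdot s_y ~-~ \sum_x h_x\cdot s_x \, ,
  \label{H}
\end{equation}
on a periodic simple cubic lattice of $N=L^3$ sites, with $L\ge3$.  The fields
$h_x\in\mathbb{C}$ are independent, with a common isotropic distribution $P$.
A sample is one choice of the fields.  Thermal averages at temperature
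$T=1/\beta>0$ are written $\langle~\rangle$, and averages over samples are
written $[~]$.  Distances are measured in the maximum norm.  The letter $C$
stands for constants which depend only on $J$, $T$ and $P$.

We call $P$ {\it regular} if it has a density $e^{-V}$, where $V$ is smooth
with $\|{\rm Hess}\,V\|\le K$, and if it obeys a Poincar\'e inequality
${\rm Var}_P\,\varphi\le C_P\int|\nabla\varphi|^2dP$.  A Gaussian is regular.
So is the distribution of $h^0+\Delta g$ for any $\Delta>0$, where $h^0$ is
isotropic with $|h^0|\le h_r$ and $g$ is an independent standard Gaussian.  In
that case the Hessian of $V$ at $h$ is
$\Delta^{-2}-\Delta^{-4}\,{\rm Cov}(h^0|h)$, which is bounded, and
$C_P\le\Delta^2\exp(4h_r^2/\Delta^2)$ by Theorem 1.2 of
Ref.~\onlinecite{BGMZ}.

Imry and Ma\cite{IM75} argued that such fields destroy ferromagnetism in
$d\le4$ dimensions.  Aizenman and Wehr\cite{AW90,AGL12} proved, under suitable
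hypotheses on $P$, that the spontaneous magnetization vanishes.  For Gaussian
fields in $d=3$, Dario, Harel and Peled\cite{DHP} bounded the spatially
averaged magnetization by an inverse power of $L$, uniformly in the boundary
conditions.  The Bragg glass theory\cite{GL95,GH96} predicts that for weak
fields the correlations decay approximately as $1/r$.

Simulations have suggested more order than this.  Fisch\cite{Fis10} studied
the distributions
\begin{equation}
  |h_x|=h_r \ \hbox{with probability } 1-p, \quad h_x=0 \ \hbox{otherwise},
  \label{fixed}
\end{equation}
at $L=64$, using a 12-state clock approximation.  He reported glassy freezing
and, in runs from a cold ({\it i.e.} aligned) start, evidence for a
$\delta$-function peak in the structure factor.  Garanin, Chudnovsky and
Proctor\cite{GCP13} found that relaxation from a cold start at $T=0$ ends in a
magnetized state.

The theorems cited above concern a spatial average in equilibrium.  A bound on
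such an average does not force the correlation to be small at each large
separation.  It does not exclude a structure factor which concentrates on a
set of wave vectors of zero volume.  Nor does it describe a run which is far
too short to equilibrate the sample.  We address these three questions here.

Let $\hat s(k)=N^{-1/2}\sum_xe^{-ik\cdot x}s_x$.  The structure factor of a
sample is
\begin{equation}
  S(k) = \frac1N\sum_{x,y}\cos\big(k\cdot(x-y)\big)\langle s_x\cdot s_y\rangle ,
\end{equation}
which is the mean of $\langle|\hat s(k)|^2\rangle$ and
$\langle|\hat s(-k)|^2\rangle$.  The usual scalar order parameter is $M^2$,
with $M=N^{-1}\sum_xs_x$.  We use a stronger one, the weight of the $n$ most
intense modes of a spin state,
\begin{equation}
  W_n ~=~ \max_{|E|=n}\ \frac1N\sum_{k\in E}|\hat s(k)|^2 \, .
\end{equation}
The set $E$ of wave vectors may depend on both the sample and the spin state.
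Note that $M^2\le W_1$ and $W_N=1$.  We write $\eta=n/N$.

\smallskip
\noindent{\bf Theorem 1.}  {\it If $P$ is regular, then for all $L$ and all
$1\le n\le N$,}
\begin{equation}
  [\langle W_n\rangle] ~\le~ C\big(\eta\ln(e/\eta)\big)^{2/7} .
  \label{T1}
\end{equation}
{\it For each $1\le q<7/5$ there is a $C_q$, independent of $L$, such that}
\begin{equation}
  \Big[\Big(\frac1N\sum_kS(k)^q\Big)^{1/q}\Big] ~\le~ C_q \, .
  \label{Lq}
\end{equation}

\noindent{\bf Theorem 2.}  {\it Let $P$ be regular, and let $\E$ denote the
joint average over fields and spins.  Let $\mathcal{G}_r$ be generated by all
the spins and fields at distance at least $r$ from the origin, where
$1\le r\le L/2$.  Then}
\begin{equation}
  \E\,\big|\E(s_0|\mathcal{G}_r)\big|^2 ~\le~ Cr^{-2/7} .
  \label{T2}
\end{equation}
{\it In particular, $|[\langle s_0\cdot s_x\rangle]|\le C|x|^{-1/7}$ for every
$x\ne0$.}
\smallskip

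For the dynamics we start from any spin state, which may depend on the sample.
A heat-bath update redraws one spin from its conditional Gibbs distribution.
We first update every spin once, in a fixed order.  From then on, each spin is
updated at rate one.  The average at time $t$ after the first sweep is written
$\langle~\rangle_t$.

\smallskip
\noindent{\bf Theorem 3.}  {\it If $P$ is regular, then for all $L$, all $n$
and all $t\ge2$,}
\begin{equation}
  [\langle W_n\rangle_t] \le C\Big(\big(\eta\ln(e/\eta)\big)^{2/7}
  +(\ln t)^{-1/4}+L^{-1/2}\Big) .
  \label{T3}
\end{equation}
{\it In particular, $[\langle M^2\rangle_t]\le C((\ln t)^{-1/4}+L^{-1/2})$.}
\smallskip

These theorems cover Eqn.~(\ref{fixed}) after an arbitrarily slight
broadening.  Without broadening, our method gives only the following.

\smallskip
\noindent{\bf Theorem 4.}  {\it For the distribution of Eqn.~(\ref{fixed})
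with $p<1$, both $\limsup_{L}[\langle M^2\rangle]$ and
$\limsup_{t}\limsup_{L}[\langle M^2\rangle_t]$ are at most
$(\beta h_r)^4/108$.}
\smallskip

Theorems 1--3 all follow from one inequality, Lemma 3 below.  It says that
aligning the spins with any pattern whatever costs an extensive amount of
relative entropy.  Its starting point, Lemma 1, is the twist argument of
Refs.~\onlinecite{AW90,AGL12,DHP}, in a form which allows arbitrary fields
outside a box.  The new steps are Lemmas 2 and 3, and their application to
conditioned and nonequilibrium states.

Let $\mu_h$ be the Gibbs measure of the sample $h$, and let
$\Phi(h)=T\ln Z(h)$.  The function $\Phi$ is convex, and its gradient in $h_y$
is $m_y(h)=\langle s_y\rangle$.  We write $\PP$ for the product distribution of
the fields, and $\E_A$ for the average over the fields in a set $A$ with the
others held fixed.  Relative entropy is denoted by $\KL(\cdot\|\cdot)$.  For a
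pattern $v=(v_y)$ we put
\[
  |v|_A^2=\sum_{y\in A}|v_y|^2 , \qquad \|v\|^2=\frac1N\sum_y|v_y|^2 .
\]

\noindent{\bf Lemma 1.}  {\it Let $B$ be a box with at most $r$ sites on each
side, and let $B^+$ be the set of sites within distance $r$ of $B$.  Fix the
fields outside $B^+$ arbitrarily, and put $G(h_B)=\E_{B^+\setminus B}\Phi$.
For every isotropic $P$ with a finite mean,}
\begin{equation}
  |G(h_B)-G(-h_B)| ~\le~ 400Jr \, .
  \label{twist}
\end{equation}
{\it If $P$ is regular, then $|\E_{B^+}m|_B\le Cr$.}
\smallskip

{\it Proof.}  Let $\psi_x=\max(0,1-{\rm dist}(x,B)/r)$.  It changes by at most
$1/r$ across a bond, and only across bonds inside $B^+$.  There are at most
$81r^3$ of these, so $\sum(\psi_x-\psi_y)^2\le81r$.  In $Z(e^{\pm i\pi\psi}h)$
we rotate each $s_x$ by $\pm\pi\psi_x$, which restores the field term, and we
apply Jensen's inequality with respect to $\mu_h$.  Adding the two results
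gives
\begin{align*}
  &\Phi(e^{i\pi\psi}h)+\Phi(e^{-i\pi\psi}h)-2\Phi(h) \\
  &\quad\ge 2J\sum_{\langle xy\rangle}\langle s_x\cdot s_y\rangle
   \big(\cos(\pi\psi_x-\pi\psi_y)-1\big) \ge -81\pi^2Jr .
\end{align*}
Both rotations reverse the fields in $B$, preserve the distribution of those
in $B^+\setminus B$, and leave the others unchanged.  Averaging therefore gives
$G(-h_B)-G(h_B)\ge-400Jr$.  Exchanging $h_B$ with $-h_B$ proves
Eqn.~(\ref{twist}).

For regular $P$ and $y\in B$, integration by parts gives
$\E_{B^+}m_y=\E_B(G\,\nabla V(h_y))$.  The $2|B|$ components of the vectors
$\nabla V(h_y)$ are odd and mutually orthogonal.  Each has second moment
$\int\partial_1^2V\,dP\le K$.  Only the odd part of $G$ contributes, and it is
bounded by $200Jr$.  Bessel's inequality gives
$|\E_{B^+}m|_B^2\le K(200Jr)^2$.  $\square$

We next allow the fields to have a correlated distribution $f\PP$, where $f$
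is a smooth positive density.  Its Fisher information is
$I(f)=\int|\nabla f|^2f^{-1}d\PP$.  We write $I_A$ for the part of this
integral which comes from derivatives at sites of $A$.

\smallskip
\noindent{\bf Lemma 2.}  {\it If $P$ is regular and $I(f)\le\iota N$, then}
\begin{equation}
  \Big\|\int mf\,d\PP\Big\| ~\le~ C\big(\iota^{1/6}+L^{-1/2}\big) .
\end{equation}

{\it Proof.}  We may assume $0<\iota<1$.  For a set $A$, put $\varphi=\sqrt f$
and $c=\E_A\varphi$.  Since $c$ does not depend on the fields in $A$, the norms
in $L^1(\PP)$ and $L^2(\PP)$ satisfy
\[
  \|f-\E_Af\|_1\le2\|\varphi^2-c^2\|_1\le4\|\varphi-c\|_2 .
\]
The Poincar\'e inequality holds for products with the same constant, so
\begin{equation}
  \|f-\E_Af\|_1 ~\le~ 2\sqrt{C_PI_A} \, .
  \label{TV}
\end{equation}

Choose $R=2^b$ with $R\le\min(\iota^{-1/3},L)<2R$.  For $0\le j\le b$,
partition the lattice by intersecting $\{0,\dots,L-1\}^3$ with the standard
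dyadic cubes of side $2^j$.  For a box $B$ of level $j$, form $B^+$ with
$r=2^j$.  Level $j$ has at most $8N/8^j$ boxes.  Each site lies in a bounded
number of the sets $B^+$ of any one level.  If $B_j$ is the box of level $j$
containing $y$, then
\begin{align}
  m_y ~=~ & (m_y-\E_{B_0^+}m_y) ~+~ \E_{B_b^+}m_y \nonumber\\
  & +~ \sum_{j<b}\big(\E_{B_j^+}m_y-\E_{B_{j+1}^+}m_y\big) .
  \label{tele}
\end{align}
We integrate each term against $f$, and bound its norm as a pattern in $y$.

Let $B$ have level $j$, and let $A$ be the box of level $j+1$ containing it.
Since $B^+\subset A^+$,
\[
  \int\big(\E_{B^+}m-\E_{A^+}m\big)f\,d\PP
  =\int(f-\E_{A^+}f)\,\E_{B^+}m\,d\PP .
\]
By Lemma 1 and Eqn.~(\ref{TV}), the norm $|\cdot|_B$ of this is at most
$C2^j\sqrt{I_{A^+}}$.  We square and sum over $B$, using the bounded overlap.
The $j$th term of the sum in Eqn.~(\ref{tele}) then contributes at most
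$C2^j\sqrt\iota$ to $\|\cdot\|$.

The first term of Eqn.~(\ref{tele}) contributes at most $C\sqrt\iota$, by the
same argument with the bound $|m_y|\le1$.  For the second term, Lemma 1 gives a
squared norm of at most $CR^2$ on each of at most $8N/R^3$ boxes, so it
contributes at most $CR^{-1/2}$.  The total is $C(R\sqrt\iota+R^{-1/2})$, and
the choice of $R$ gives the result.  $\square$

Conditioning on the spins can produce a field distribution with a large Fisher
information, but we can control its entropy.  To pass from one to the other we
smooth the distribution by a diffusion, a device familiar from the work of
Otto and Villani.\cite{OV00}

\smallskip
\noindent{\bf Lemma 3.}  {\it Let $P$ be regular, and let $Q$ be any joint
distribution of fields and spins.  Suppose its field marginal is $f\PP$ with
$f$ bounded, and let $Q_h$ be the distribution of the spins given $h$.  If}
\[
  \KL(f\PP\|\PP)\le\sigma N , \qquad
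  \int\KL(Q_h\|\mu_h)f\,d\PP\le\delta N ,
\]
{\it then}
\begin{equation}
  \|\E_Qs\|^2 ~\le~ C\big(\sigma^{2/7}+\delta^{1/2}+L^{-1}\big) .
  \label{main}
\end{equation}

{\it Proof.}  We may assume that $\sigma$, $\delta$ and $\lambda=\|\E_Qs\|$ are
positive.  For $a>0$ define the fixed pattern $u=(a/\lambda)\E_Qs$, so that
$\|u\|=a$.  Put $\chi(h)=\Phi(h+u)-\Phi(h)$.  Then $e^{\beta\chi}$ is the
$\mu_h$ average of $\exp(\beta\sum_yu_y\cdot s_y)$.  The Gibbs variational
inequality, applied to $Q_h$ and averaged over $h$, gives
\begin{equation}
  a\lambda N ~\le~ \int\chi f\,d\PP ~+~ T\delta N .
  \label{gibbs}
\end{equation}
The function $\chi$ is bounded, and $|\nabla\chi|\le2\sqrt N$.

Let every field evolve independently by the diffusion with generator
$\nabla^2-\nabla V\cdot\nabla$, which is reversible with respect to $P$.  Let
$f_\tau$ be the resulting density at time $\tau$.  We use the standard
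identities\cite{BGL14}
\begin{gather*}
  \frac{d}{d\tau}\KL(f_\tau\PP\|\PP)=-I(f_\tau), \\
  \frac{d}{d\tau}\int\chi f_\tau\,d\PP=-\int\nabla\chi\cdot\nabla f_\tau\,d\PP .
\end{gather*}
The first gives $\int_0^\infty I(f_\tau)d\tau\le\sigma N$.  With
$\epsilon=\sigma^{1/7}$, there is thus a $\tau\in(0,\epsilon]$ for which
$I(f_\tau)\le\sigma^{6/7}N$.  The second identity and two uses of the
Cauchy--Schwarz inequality give
\begin{align}
  \Big|\int\chi(f-f_\tau)\,d\PP\Big|
  &\le2\sqrt N\int_0^\epsilon\sqrt{I(f_{\tau'})}\,d\tau' \nonumber\\
  &\le2N\sqrt{\epsilon\sigma} ~=~ 2N\sigma^{4/7} .
  \label{smooth}
\end{align}

By convexity, $\chi(h)\le\sum_yu_y\cdot m_y(h+u)$.  If $h$ has the distribution
$f_\tau\PP$, then $h+u$ has a density $\tilde f$ with respect to $\PP$, and
\[
  (\nabla_y\ln\tilde f)(h+u)=\nabla_y\ln f_\tau(h)
  +\nabla V(h_y+u_y)-\nabla V(h_y).
\]
Hence $I(\tilde f)\le2(\sigma^{6/7}+K^2a^2)N$.  Lemma 2 applied to $\tilde f$
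yields
\[
  \int\chi f_\tau\,d\PP\le CaN\big(\sigma^{1/7}+a^{1/3}+L^{-1/2}\big) .
\]
Together with Eqns.~(\ref{gibbs}) and (\ref{smooth}), this gives
\[
  \lambda\le C\big(\sigma^{1/7}+a^{1/3}+L^{-1/2}\big)
  +(2\sigma^{4/7}+T\delta)/a .
\]
The choice $a=\sigma^{3/7}+\delta^{3/4}$ proves Eqn.~(\ref{main}).  $\square$

{\it Proof of Theorem 1.}  We prove a more general statement, which will also
give Theorem 3.  Draw $h$ from $\PP$, and draw the spins from any distribution
$\nu_h$ with $[\KL(\nu_h\|\mu_h)]\le\delta N$.  We claim that
\begin{equation}
  \E W_n ~\le~ C\Big(\big(\eta\ln(e/\eta)\big)^{2/7}+\delta^{1/2}\Big) .
  \label{gen}
\end{equation}
The method is to condition on a short description of the dominant modes.  The
use of mutual information to pay for such an adaptive choice is familiar in
statistics.\cite{RZ20}

For each set $E$ of $n$ wave vectors, the corresponding plane waves span a
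space of real dimension $2n$.  Fix a $\frac12$-net of its unit sphere, in the
norm $\|\cdot\|$, with at most $5^{2n}$ points.  Given a spin state, let $E$ be
a maximizing set in the definition of $W_n$.  The projection of $s$ on its span
has norm $Y=\sqrt{W_n}\le1$.  Let $v$ be a point of the net nearest to the
direction of this projection.  Then $N^{-1}\sum_yv_y\cdot s_y\ge Y/2$.

Put $X=(E,v,\lfloor NY\rfloor)$.  This variable determines $v$, and it
determines $Y$ to within $1/N$.  Therefore
\begin{equation}
  Y ~\le~ 2\,\|\E(s|X)\|+1/N .
  \label{Y}
\end{equation}
The number of possible values of $X$ is at most $\binom Nn5^{2n}(N+1)$, which
is at most $e^{\sigma N}$ with $\sigma=6\eta\ln(e/\eta)$.

Apply Lemma 3 to the distribution conditioned on each value of $X$.  Its field
marginal has a bounded density, because we condition on an event of positive
probability.  Averaged over $X$, the first relative entropy in Lemma 3 is the
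mutual information between $X$ and $h$, which is at most $\sigma N$.  The second
is $[\KL(\nu_h\|\mu_h)]$ plus the mutual information between $X$ and $s$ given
$h$, so it is at most $(\delta+\sigma)N$.  The right side of Eqn.~(\ref{main})
is concave, and thus
\[
  \E\|\E(s|X)\|^2\le C\big(\sigma^{2/7}+(\delta+\sigma)^{1/2}+L^{-1}\big) .
\]
Since $1/N\le\sigma\le6$, both $\sigma^{1/2}$ and $L^{-1}$ are at most
$C\sigma^{2/7}$.  Now Eqn.~(\ref{Y}) gives Eqn.~(\ref{gen}), and the case
$\nu_h=\mu_h$ is Eqn.~(\ref{T1}).

In a given sample, the $n$th largest value of $S(k)$ is at most
$\langle W_n\rangle/\eta$.  Group the modes by rank into the ranges
$2^j\le n<2^{j+1}$, and put $\eta_j=2^j/N$.  By the triangle inequality in
$L^q$, the left side of Eqn.~(\ref{Lq}) is at most
\[
  \sum_j\eta_j^{1/q-1}[\langle W_{2^j}\rangle]
  \le C\sum_j\eta_j^{1/q-5/7}\big(\ln(e/\eta_j)\big)^{2/7} .
\]
This is bounded uniformly in $L$ when $q<7/5$.  $\square$

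{\it Proof of Theorem 2.}  We may assume $r\ge3$.  Let $B$ be a cube of side
$r$.  Remove the $6r^2$ bonds which join $B$ to the rest of the lattice, and add
the $3r^2$ bonds which make $B$ periodic.  This changes $H$ by at most $9Jr^2$.
It therefore changes the joint density of fields and spins by a factor between
$e^{-w}$ and $e^w$, where $w=18\beta Jr^2$.  In the modified system, the
variables in $B$ are independent of those outside.  They have the equilibrium
joint distribution of a periodic lattice of side $r$.

Now let $\mathcal{F}$ be generated by the spins and fields outside $B$.  In the
original system, the distribution of the variables in $B$ given $\mathcal{F}$
has density at most $e^{2w}$ with respect to that periodic distribution.  By
the chain rule, each of the two relative entropies in Lemma 3 is at most $2w$.
Lemma 3 on the lattice of side $r$, with $\sigma=\delta=36\beta J/r$, gives
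\[
  r^{-3}\sum_{y\in B}|\E(s_y|\mathcal{F})|^2\le Cr^{-2/7}
\]
almost surely.

For $y\in B$, every site at distance at least $r$ from $y$ lies outside $B$.
By Jensen's inequality and translation invariance, each
$\E|\E(s_y|\mathcal{F})|^2$ is thus at least $\E|\E(s_0|\mathcal{G}_r)|^2$.
This proves Eqn.~(\ref{T2}).  Finally, for $r=|x|$ we have
$[\langle s_0\cdot s_x\rangle]=\E(\E(s_0|\mathcal{G}_r)\cdot s_x)$, and the
Cauchy--Schwarz inequality gives the pointwise bound.  $\square$

Theorem 3 does not require the sample to reach equilibrium.  It is enough that
the excess free energy per site be small.  Holley\cite{Hol71} used the decrease
of this quantity to study stochastic Ising models.  The following quantitative
form combines standard entropy estimates.\cite{HS87,CMT15,BLM13}

\smallskip
\noindent{\bf Lemma 4.}  {\it Let $\nu_t$ be the distribution of the spins at
time $t\ge2$.  For every sample and every initial state,}
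\begin{equation}
  \KL(\nu_t\|\mu_h) ~\le~ CN\big((\ln t)^{-1/2}+L^{-1}\big) .
\end{equation}

{\it Proof.}  Write $\mu=\mu_h$, and let $\pi$ be the product measure obtained
by setting $J=0$.  Then $|\ln(d\mu/d\pi)|\le6\beta JN$.  Each update of the
first sweep has density at most $e^{12\beta J}$ with respect to its factor of
$\pi$.  Thus $D(t)=\KL(\nu_t\|\mu)$ satisfies $D(0)\le18\beta JN$.

Let $F=d\nu_t/d\mu$.  For a set $A$, let $\mu_AF$ be the conditional
expectation of $F$ given the spins outside $A$, and put
$\Ent_A=\int F\ln(F/\mu_AF)\,d\mu$.  Jensen's inequality gives
\begin{equation}
  D'(t)=\sum_x\int(\mu_xF-F)\ln F\,d\mu ~\le~ -\sum_x\Ent_x .
  \label{diss}
\end{equation}
In particular $\KL(\nu_t\|\pi)\le24\beta JN$ at all times.

Consider a box with sides at most $\ell=2^b$, with arbitrary fields and
boundary spins.  We claim that its Gibbs measure satisfies
\begin{equation}
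  \Ent_{\rm box}\le K_\ell\sum_{x\in\rm box}\Ent_x , \qquad
  K_\ell=e^{8\beta J\ell^2} ,
  \label{AT}
\end{equation}
for every positive function $F$.  For one site the constant is 1.  For a
product of measures, the constant is at most the largest constant of a factor,
because entropy is subadditive.\cite{BLM13}  Changing the energy by a function
of oscillation $U$ multiplies the constant by at most
$e^{\beta U}$.\cite{HS87,CMT15}  This last fact follows by writing each entropy
as the infimum of $\int(F\ln(F/c)-F+c)\,d\mu$ over positive functions $c$ of
the conditioned spins, since the integrand is nonnegative.  A box with sides at
most $2^j$ splits into boxes with sides at most $2^{j-1}$ when at most
$3\cdot4^j$ bonds are removed, and then $U\le6J4^j$.  Summing over $j\le b$
proves Eqn.~(\ref{AT}).

For $\ell\le L$, let $\Gamma$ be the set of sites with at least one coordinate
in $\{0,\ell,2\ell,\dots\}$.  Then $|\Gamma|\le6N/\ell$.  Given the spins on
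$\Gamma$, the measure $\mu$ is a product over boxes with sides at most $\ell$.
The chain rule and Eqn.~(\ref{AT}) give
\[
  D(t)\le K_\ell\sum_x\Ent_x+\KL(\nu_t^\Gamma\|\mu^\Gamma) ,
\]
where the superscript denotes the marginal on $\Gamma$.  Removing the at most
$6|\Gamma|$ bonds which touch $\Gamma$ turns $\mu^\Gamma$ into $\pi^\Gamma$.
The last term is therefore at most
$\KL(\nu_t^\Gamma\|\pi^\Gamma)+72\beta JN/\ell$.

The same holds for every translate of $\Gamma$, and each site belongs to at
most a fraction $6/\ell$ of the translates.  As $\pi$ is a product measure,
Shearer's inequality bounds the average of $\KL(\nu_t^\Gamma\|\pi^\Gamma)$ over
the translates by $(6/\ell)\KL(\nu_t\|\pi)\le144\beta JN/\ell$.  With
Eqn.~(\ref{diss}) we obtain $K_\ell D'\le-D+216\beta JN/\ell$.  Hence
\[
  D(t)/N ~\le~ 216\beta J/\ell+18\beta J\,e^{-t/K_\ell} .
\]
Take $\ell$ to be the largest power of 2 with $\ell\le L$ and
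$K_\ell\le\sqrt t$.  If there is none, then $t$ is bounded and the estimate on
$D(0)$ suffices.  $\square$

{\it Proof of Theorem 3.}  Insert Lemma 4 into Eqn.~(\ref{gen}).  For the last
statement take $n=1$ and use $M^2\le W_1$.  $\square$

{\it Proof of Theorem 4.}  A field of fixed length cannot be translated, so the
integration by parts in Lemma 1 needs a substitute.  Regard $m_y$ as a function
of $h_y$ in the whole plane.  Since $|s_y|=1$, we have
$\nabla^2\Phi=\beta(1-|m_y|^2)$.  Differentiating once more gives
$\nabla^2m_y=-2\beta^2\Sigma m_y$, where $\Sigma$ is the thermal covariance
matrix of $s_y$.  Its trace is $1-|m_y|^2$, so
\[
  |\nabla^2m_y|\le2\beta^2|m_y|(1-|m_y|^2)\le\kappa=4\beta^2/(3\sqrt3) .
\]
The mean of $m_y$ over the circle $|h_y|=\rho$ therefore has a derivative in
$\rho$ of size at most $\kappa\rho/2$.  Let $\bar m_y$ be the mean of $m_y$ over
the disk $|h_y|\le h_r$.  Integrating, we find that the circle means at
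$\rho=0$ and at $\rho=h_r$ both lie within
\[
  m_*=\kappa h_r^2/8=(\beta h_r)^2/(6\sqrt3)
\]
of $\bar m_y$.  Thus $|\E_ym_y-\bar m_y|\le m_*$.

The divergence theorem gives $\bar m_y=2\,\E_y(h_y\Phi)/((1-p)h_r^2)$.  Let $B$
be a cube of side $r$.  The components of the $h_y$ with $y\in B$ are odd and
orthogonal.  So Eqn.~(\ref{twist}) and Bessel's inequality give
$|\E_{B^+}\bar m|_B\le Cr$, as in Lemma 1.  For any fields outside $B^+$, it
follows that
\[
  r^{-3}\sum_{y\in B}|\E_{B^+}m_y|\le m_*+Cr^{-1/2} .
\]

Now add a uniform field $a\hat e$, where $|\hat e|=1$.  Its part outside $B^+$
is allowed in the last bound, and its part inside $B^+$ changes $m_y$ by at
most $27\beta ar^3$.  Given $\epsilon>0$, choose $r$ large and then $a$ small.
By translation invariance, the sample-averaged magnetization in this field is
at most $m_*+\epsilon$ for all $L\ge r$.  By convexity,
$[\Phi(h+a\hat e)-\Phi(h)]\le aN(m_*+\epsilon)$.

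We pass to $M^2$ by the argument of Griffiths.\cite{Grif66}  Changing one field
changes $\Phi(h+a\hat e)-\Phi(h)$ by at most $4h_r$.  By the bounded
differences inequality,\cite{BLM13} this quantity exceeds its mean by
$a\epsilon N$ with a probability exponentially small in $N$.  For all other
samples, Markov's inequality for $\exp(\beta aN\hat e\cdot M)$ gives
$\mu_h(\hat e\cdot M\ge m_*+3\epsilon)\le e^{-\beta a\epsilon N}$.  Using
finitely many directions $\hat e$, we conclude that the event
$|M|\ge m_*+4\epsilon$ has joint probability at most $e^{-cN}$ for large $L$,
where $c>0$ does not depend on $L$.  Since $m_*^2=(\beta h_r)^4/108$, this
proves the equilibrium bound.

At time $t$, the entropy inequality bounds the probability of the same event
by $([\KL(\nu_t\|\mu_h)]+\ln2)/(cN)$.  By Lemma 4, this tends to zero as
$L\to\infty$ and then $t\to\infty$.  $\square$

To interpret Theorem 1, regard $S(k)$ as a step function on the Brillouin zone.
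The $L^q$ norm is lower semicontinuous under weak convergence.  Every limit in
distribution of the measures $S(k)\,d^3k$ therefore almost surely has a density
in $L^q$, for all $q<7/5$.  This excludes Bragg peaks, including peaks whose
positions depend on the sample, and it excludes a singular continuous part.  If
the limit diverges as $|k|^{-\alpha}$, then $\alpha\le15/7\approx2.14$.  The
sum rule alone requires only $\alpha<3$, and the slopes fitted in
Ref.~\onlinecite{Fis10} at $L=64$ were 3.1 and 3.2 in magnitude.

The quantity in Theorem 2 resembles the point-to-set correlation used in the
theory of glasses.\cite{BB04}  It differs in that the fields near the origin
are averaged over, as they must be, since they polarize the spin in any one
sample.  Thus the theorem does not rule out a glass transition.  Likewise,
Theorem 3 allows cold-start order to last for a very long time, which is
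consistent with the freezing seen in Refs.~\onlinecite{Fis10,GCP13}.  What it
shows is that, at any $T>0$, a bound on this time is independent of the size of
the sample.

We do not claim that our exponents are optimal.  The Bragg glass theory
suggests $\alpha\approx2$, which would correspond to an exponent near $1/3$ in
Eqn.~(\ref{T1}), and it suggests a much faster pointwise decay than we prove.
Lemma 1 needs continuous spins, so nothing here applies to the clock model
itself.

The constants in Theorems 1--3 diverge as the broadening is removed, and we
have not proved those theorems for Eqn.~(\ref{fixed}).  The two cases studied
in Ref.~\onlinecite{Fis10} have $h_r/J=1.5$ and 2, with estimated transitions
at $T/J=1.40625$ and 1.5625.  At those temperatures, Theorem 4 limits any
long-range order of the $XY$ model to $M^2\le0.012$ and $M^2\le0.025$,
respectively.  We have not examined whether these singular distributions meet
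the hypotheses of Ref.~\onlinecite{AW90}.  Where that theorem applies, it is
stronger than the equilibrium half of Theorem 4.

In summary, for regular isotropic fields of any strength, ordering the 3D RFXYM
in any pattern costs an extensive amount of relative entropy.  It follows that
the structure factor is absolutely continuous, that the averaged correlations
decay pointwise as a power of the distance, and that order imposed by a cold
start disappears at every positive temperature, even in an infinite sample.

\end{document}
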